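\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,microtype}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bZ{\mathbb Z}\def\bA{\mathbb A}
\def\bH{\mathbb H}\def\bT{\mathbb T}
\def\cO{\mathcal O}\def\cF{\mathcal F}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\A{\mathsf A}\def\T{\mathsf T}\def\HH{\mathsf H}
\def\Ab{\bar{\mathsf A}}\def\Tb{\bar{\mathsf T}}
\def\fc{\mathfrak c}\def\fS{\mathfrak S}\def\fsl{\mathfrak{sl}}
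\def\dd{\partial}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\def\Confb{\overline{\Conf}}

\begin{document}
\title[Higgs moduli spaces and Hilbert schemes]{The cohomology of Higgs moduli spaces is the top cohomology of Hilbert schemes of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the moduli space of stable Higgs bundles of coprime rank $n$ and degree $d$ on a curve. Hamiltonian vector fields on the plane are known to act on $H^\bullet(M)[x,y]$, and Dotsenko and Mozgovoy suggested that actions of this kind come from automorphisms of the plane. We prove that $H^\bullet(M)[x,y]$ is the top cohomology of a natural vector bundle on the Hilbert scheme of $n$ points of the plane, and we compute all the other cohomology groups of this bundle. As a consequence, we find all relations between the tautological generators of the ring $H^\bullet(M)$, in every rank.
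\end{abstract}

\maketitle

\section{Introduction}

The Lie algebra $\HH_2$ of polynomial Hamiltonian vector fields on the plane acts on spaces of very different origin. It acts on the Hilbert scheme $X_n$ of $n$ points of the plane, and so on the cohomology of natural vector bundles on $X_n$, such as those studied by Haiman \cite{Hai2}. It also acts on $H^\bullet(M_{n,d})[x,y]$, where $M_{n,d}$ is the moduli space of stable Higgs bundles of coprime rank $n$ and degree $d$ on a smooth projective curve of genus $g\ge1$. Hausel, Mellit, Minets and Schiffmann \cite{HMMS} built this second action out of Hecke correspondences, and no plane is visible in its construction. These modules led Dotsenko and Mozgovoy \cite{DM} to study Weyl modules over the subalgebra $L_0(\HH_2)$ of fields that vanish at the origin. They pointed out that $H^\bullet(M_{n,d})[x,y]$ resembles a module coinduced from $L_0(\HH_2)$ without being one, and they speculated that automorphisms of the plane are behind at least some of these actions. In this paper we show that the second family of spaces is a part of the first.

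Much is known about the ring $H^\bullet(M_{n,d})$, which is also the cohomology ring of the twisted $GL_n$-character variety. It is generated by tautological classes \cite{Mar}, its Betti numbers were computed by Schiffmann \cite{Sch} and Mellit \cite{Mel1}, and its perverse and weight filtrations agree \cite{MS,HMMS}. The graded dimension of its pure part was recently found by Schiffmann and Vasserot \cite{SV}. The relations between the generators were determined by Hausel and Thaddeus \cite{HT} in rank two. To our knowledge, they have not been determined in any higher rank, although the same problem for stable vector bundles was solved in \cite{EK}.

There is a numerical link with Hilbert schemes. Let $\Omega^\bullet$ be the exterior algebra of the cotangent bundle of $X_n$, let $\cO(1)$ be the determinant of the tautological bundle, and put
\[
\cF_n=(\Omega^\bullet)^{\otimes g}\otimes\cO(1-g).
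\]
Chuang, Diaconescu and Pan \cite{CDP} observed that the equivariant Euler characteristics of these bundles, or of their duals, are the coefficients of the series in the conjecture of Hausel and Rodriguez-Villegas \cite{HRV} on mixed Hodge polynomials. Apart from the twist, the cohomology of $\cF_n$ is the space that Rozansky and Witten \cite{RW} attach to a surface of genus $g$. Our main result is the following.

\begin{itheorem}\label{th:A}
There is an isomorphism
\[
H^\bullet(M_{n,d})[x,y]\cong H^{n-1}(X_n,\cF_n).
\]
It takes cup products with the tautological generators to multiplications by functions and $1$-forms, contractions, and Lie derivatives. More generally, for all $r\ge1$,
\[
\bigoplus_{n\ge1}H^{n-r}(X_n,\cF_n)\cong\Lambda^r\Big(\bigoplus_{m\ge1}H^\bullet(M_{m,1})[x,y]\Big),
\]
where the exterior power is taken in the graded sense.
\end{itheorem}

The isomorphism is explicit enough to give the ring structure. The tautological classes that do not depend on the choice of a universal bundle generate a free supercommutative algebra $\Tb$. Evaluation on a sum of $n$ line bundles of variable degrees $s_i$ embeds it into
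\[
\A=\bC[y_1,\dots,y_n,s_1,\dots,s_n]\otimes\Lambda(\theta_i^a:1\le i\le n,\ 1\le a\le 2g),
\]
see Section \ref{sec:taut}. Let $\fc_\ell\subset\A$ be the ideal generated by the products $\prod_{i\in A,\,j\notin A}(y_i-y_j)^\ell$ for all nonempty proper subsets $A\subset\{1,\dots,n\}$. Put $\Delta=\prod_{i<j}(y_j-y_i)$. For an alternating translation-invariant polynomial $f(x_1,\dots,x_n;y_1,\dots,y_n)$ on $(\bA^2)^n$, the operator
\[
D_f=\Delta^{-1}f(\dd/\dd s_1,\dots,\dd/\dd s_n;y_1,\dots,y_n)
\]
preserves $\Tb$.

\begin{itheorem}\label{th:B}
Fix any $k>gn$. The kernel of the surjection $\Tb\to H^\bullet(M_{n,d})$ is spanned by the elements $D_{f_1}\cdots D_{f_k}\phi$ with $\phi\in\Tb\cap\fc_{2g-2+k}$.
\end{itheorem}

By Theorem \ref{th:A}, the group of all polynomial automorphisms of the plane acts on $H^\bullet(M_{n,d})[x,y]$, and this space has a finite filtration by coinduced modules. Taking characters gives the formula conjectured in \cite{HRV}. For $n\le3$ we also show that $H^\bullet(M_{n,d})$ is the maximal integrable quotient of $\Tb$, so it is obtained by the construction that defines Weyl modules.

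The proof presents both sides of Theorem \ref{th:A} as quotients of one algebra. We first compare the two kernels when the Higgs field is allowed $k>gn$ poles and $\cF_n$ is twisted by $\cO(-k)$. Both turn out to be $\Tb\cap\fc_{2g-2+k}$. We then remove the poles by the operators $D_f$, which are sections of $\cO(1)$ on one side and Hecke modifications on the other. We rely on Markman's theorem and on the Betti numbers computed in \cite{Mel1,MO}; the $P=W$ theorem is not used. Several ideas come from earlier work. Hypertoric local models near nodal spectral curves appear in \cite{MM}. Ideals like $\fc_\ell$ occur in the cohomological Hall algebras of symmetric quivers \cite{Ef}. The passage from generic residues to Higgs fields without poles is used in \cite{HMMS} and, for character varieties, in \cite{Mel2}. For affine Springer fibers, sections of $\cO(1)$ are realized by Hecke operators in \cite{GKO}.

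\medskip
Section \ref{sec:local} identifies $\Tb$ with a local cohomology group on the Hilbert scheme. Section \ref{sec:hilb} studies the cohomology of the twists of $\cF_n$. Section \ref{sec:higgs} treats Higgs bundles and proves both theorems, and Section \ref{sec:appl} contains the applications.

\section{Tautological classes and local cohomology}\label{sec:local}

\subsection{Notation}
We work over $\bC$. We fix a smooth projective curve $C$ of genus $g\ge1$ with canonical bundle $K$, and coprime integers $n\ge1$ and $d$. For $k\ge0$, choose distinct points $p_1,\dots,p_k\in C$ and put
\[
L=K(p_1+\dots+p_k),\qquad \ell=\deg L=2g-2+k,\qquad \cF_n^k=\cF_n\otimes\cO(-k).
\]
Let $M^k$ be the moduli space of stable pairs $(E,\varphi\colon E\to E\otimes L)$ of rank $n$ and degree $d$. It is smooth and carries a universal bundle \cite{Nit}, and $M^0=M_{n,d}$.

Let $\pi\colon X_n\to Y_n=\Sym^n\bA^2$ be the Hilbert--Chow morphism, and let $Y_n^r\subset Y_n$ be the closed set of cycles supported at no more than $r$ points. We use the following standard facts \cite{Nak,Hai1}.
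\begin{itemize}
\item The variety $X_n$ is smooth and symplectic, $\pi$ is projective, and the fibers over $Y_n^r\setminus Y_n^{r-1}$ are irreducible of dimension $n-r$. Hence, for a quasi-coherent sheaf $\cG$, the module $H^{n-r}(X_n,\cG)$ is supported on $Y_n^r$, and it vanishes for $r\le0$.
\item The reduced subschemes form the complement $X_n^\circ=\Conf_n/\fS_n$ of a divisor, where $\Conf_n$ is the ordered configuration space.
\item The pullback of $\cO(1)$ to $\Conf_n$ is trivial. Alternating polynomials extend to sections of $\cO(1)$, which generate it and embed $X_n$ into a projective space over $Y_n$.
\end{itemize}
A bar denotes the locus where the center of mass is the origin, so that $X_n=\bar X_n\times\bA^2$ and $\Conf_n=\Confb_n\times\bA^2$. A translation-equivariant sheaf $\cG$ is pulled back from $\bar X_n$. We denote its restriction by the same letter; thus
\[
H^i(X_n,\cG)=H^i(\bar X_n,\cG)[x,y].
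\]
Let $P\subset\bar X_n$ be the fiber of $\pi$ over the origin. The canonical bundle of $\bar X_n$ is trivial. For a vector bundle $\cG$ on $\bar X_n$, the space $H^{n-1}(\bar X_n,\cG)$ is finite-dimensional, and formal duality \cite[III.3]{Har} gives
\begin{equation}\label{eq:dual}
H^{n-1}(\bar X_n,\cG)^*\cong H^{n-1}_P(\bar X_n,\cG^\vee).
\end{equation}

\subsection{Tautological classes}\label{sec:taut}
Let $\omega\in H^2(C)$ be the class of a point, and let $\gamma_1,\dots,\gamma_{2g}$ be a symplectic basis of $H^1(C)$ with $\gamma_a\gamma_{a+g}=\omega$. Consider the elements
\[
c_i=y_i+\sum_a\theta_i^a\gamma_a+s_i\omega\in\A\otimes H^\bullet(C).
\]
For a symmetric polynomial $F$ in $n$ variables, write
\[
F(c_1,\dots,c_n)=\beta_F+\sum_a\psi_F^a\gamma_a+\alpha_F\omega .
\]
If $F_i$ and $F_{ij}$ denote the partial derivatives of $F$ at $(y_1,\dots,y_n)$, then
\begin{equation}\label{eq:classes}
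\beta_F=F(y),\qquad \psi_F^a=\sum_iF_i\theta_i^a,\qquad
\alpha_F=\sum_iF_is_i-\sum_{i,j}\sum_{a\le g}F_{ij}\theta_i^a\theta_j^{a+g}.
\end{equation}
Let $\T\subset\A$ be the subalgebra generated by these elements. We write $\alpha_m,\beta_m,\psi_m^a$ when $F$ is the $m$-th power sum. Those with $1\le m\le n$ generate $\T$ freely, since the matrix $(my_i^{m-1})$ has determinant $n!\,\Delta\ne0$. A family of bundles of rank $n$ on $C$ therefore defines a homomorphism from $\T$ to the cohomology of its base, by substituting the Chern roots for the $c_i$.

Let $\Ab\subset\A$ and $\Tb\subset\T$ be the subalgebras killed by $\sum_i\dd/\dd y_i$ and $\sum_i\dd/\dd s_i$. Then $\T=\Tb[\alpha_1,\beta_1]$, and $\Tb$ is generated by the $\psi_1^a$ and by the classes \eqref{eq:classes} with translation-invariant $F$. The universal bundle defines a homomorphism $\Tb\to H^\bullet(M^k)$ that does not depend on its choice. We put
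\[
I^k=\Ker\big(\Tb\to H^\bullet(M^k)\big).
\]
By Markman's theorem \cite{Mar}, in the form recalled in \cite[\S4.1]{HRV}, we have $\Tb/I^0=H^\bullet(M^0)$.

On $\T$, the chain rule gives
\begin{equation}\label{eq:chain}
\frac{\dd}{\dd s_i}=\sum_{m=1}^nmy_i^{m-1}\frac{\dd}{\dd\alpha_m}.
\end{equation}
Hence $D_f$ is a polynomial in the $\beta_m$ and the $\dd/\dd\alpha_m$. It preserves $\T$, and it preserves $\Tb$ because $f$ is translation-invariant.

\subsection{The algebra $\Tb$ as local cohomology}
We regard $(\Omega^\bullet)^{\otimes g}$ as the exterior algebra of $(\Omega^1)^{\oplus g}$. The algebra $\A$ acts on the pullback of $\cF_n^k$ to $\Conf_n$ as follows. The element $y_i$ acts by multiplication, and $s_i$ acts by $-\dd_{x_i}$. For $a\le g$, the elements $\theta_i^a$ and $\theta_i^{a+g}$ act in the $a$-th factor, by the product with $dy_i$ and by the contraction with $\dd_{x_i}$ respectively.

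A symmetric polynomial $F(y)$ is a function on $X_n$, with Hamiltonian vector field $v_F=-\sum_iF_i\dd_{x_i}$. By \eqref{eq:classes}, the generators of $\T$ act by
\begin{equation}\label{eq:cartan}
\beta_F=F,\qquad\psi_F^a=dF^{(a)}\wedge,\qquad\psi_F^{a+g}=-\iota^{(a)}_{v_F},\qquad\alpha_F=\mathrm{Lie}_{v_F},
\end{equation}
where the superscript indicates the factor. These operators are regular on $X_n$. Thus $\T$ acts on the sheaf $\cF_n^k$, and $\Tb$ acts on its restriction to $\bar X_n$.

The local cohomology of the pullback of $\cF^k_n$ along $\{x_1=\dots=x_n=0\}\subset\Conf_n$ is the free module $\A[\Delta^{-1}]v$, where
\[
v=\Big[\frac1{x_1\cdots x_n}\Big](dx_1\wedge\dots\wedge dx_n)^{\otimes g}.
\]
Multiplication by $x_i$ acts on it as $\dd/\dd s_i$. The corresponding group on $\Confb_n$ is obtained by removing the K\"unneth factor $H^1_{x=0}(\bA^2,\cO)$, that is, by taking the common kernel of $\sum x_i$ and $\sum\dd_{y_i}$. So it equals $\Ab[\Delta^{-1}]v$.

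Let $Z\subset X_n$ be the closed subvariety of subschemes of the line $x=0$, and let $\bar Z=Z\cap\bar X_n$.

\begin{lemma}\label{lm:T}
The $\Tb$-module $H^{n-1}_{\bar Z}(\bar X_n,\cF_n^k)$ is free of rank one, on a generator whose pullback to $\Confb_n$ is $\Delta^{-\ell}v$. In terms of these generators, the multiplication $\cF_n^{k+1}\to\cF_n^k$ by an alternating translation-invariant polynomial $f$ induces $D_f$.
\end{lemma}

\begin{proof}
Let $U\subset X_n$ consist of the subschemes on which $1,y,\dots,y^{n-1}$ is a basis of the functions. On such a subscheme we write $x=\sum_{m=1}^nmt_my^{m-1}$. Then $U$ is an affine space with coordinates $\beta_m,t_m$, the section $\Delta$ trivializes $\cO(1)$ on $U$, and $Z=\{t=0\}$. Moreover, $v_{\beta_m}=-\dd/\dd t_m$, and this field preserves $\Delta$. By \eqref{eq:cartan}, the group $H^n_Z(U,\cF_n^k)$ is the free $\T$-module generated by
\[
\Big[\frac1{t_1\cdots t_n}\Big](dt_1\wedge\dots\wedge dt_n)^{\otimes g}\,\Delta^{1-g-k}.
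\]
The linear substitution $x_i=\sum_m mt_my_i^{m-1}$ has determinant $n!\,\Delta$, and $[1/t_1\cdots t_n]$ is killed by every $t_m$. So, up to a constant, this generator pulls back to
\[
\Delta\cdot\Delta^{-g}\cdot\Delta^{1-g-k}v=\Delta^{-\ell}v .
\]
Taking the common kernel of $\sum x_i$ and $\sum\dd_{y_i}$ gives the first claim. The second holds because $x_i$ acts as $\dd/\dd s_i$.
\end{proof}

\begin{lemma}\label{lm:onto}
For every vector bundle $\cG$ on $\bar X_n$, the map $H^{n-1}_{\bar Z}(\bar X_n,\cG)\to H^{n-1}(\bar X_n,\cG)$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:dual}, we must show that a class $c\in H^{n-1}_P(\bar X_n,\cG^\vee)$ orthogonal to the image is zero. The chart $\bar U=U\cap\bar X_n$ has coordinates $\beta_m,t_m$ with $m\ge2$, and in it $\bar Z=\{t=0\}$ and $P=\{\beta=0\}$. The pairing of $c$ with a class supported on $\bar Z$ is the residue at the origin of $\bar U$. The residue pairing between $H^{n-1}_{\beta=0}(\bar U,\cG^\vee)$ and $H^{n-1}_{t=0}(\bar U,\cG)$ is nondegenerate, so $c$ vanishes on $\bar U$. Thus $c$ comes from local cohomology supported on $P\setminus\bar U$. Since $P$ is irreducible, this set has codimension at least $n$ in $\bar X_n$, and so $c=0$.
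\end{proof}

We obtain a surjection $\Tb\to H^{n-1}(\bar X_n,\cF_n^k)$, and we denote its kernel by $J^k$. Our goal is to prove that $I^0=J^0$.

\begin{lemma}\label{lm:descent}
We have $J^k=\sum_fD_fJ^{k+1}$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ follows from Lemma \ref{lm:T}. Choose translation-invariant alternating polynomials $f_1,\dots,f_p$ that generate $\cO(1)$ on $\bar X_n$. They give an exact sequence of vector bundles
\[
0\to\cK\to(\cF_n^{k+1})^{\oplus p}\to\cF_n^k\to0.
\]
The functor $H^{n-1}_{\bar Z}$ is exact on vector bundles, so an element of $J^k$ lifts to $\Tb^{\oplus p}$. The image of the lift in $H^{n-1}(\bar X_n,\cF_n^{k+1})^{\oplus p}$ comes from $H^{n-1}(\bar X_n,\cK)$. By Lemma \ref{lm:onto} applied to $\cK$, we can change the lift so that this image is zero.
\end{proof}

\section{Cohomology of the Hilbert scheme}\label{sec:hilb}

In this section $k\ge0$ is fixed and $n$ varies. We put
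\[
V_n^r=H^{n-r}(X_n,\cF_n^k),\qquad Q_n=V_n^1=\bar Q_n[x,y],
\]
and view these modules as coherent sheaves on $Y_n$.

\subsection{Symmetric powers}\label{sec:sym}
For a composition $\mu=(\mu_1,\dots,\mu_r)$ of $n$, let $Y_\mu\subset\prod Y_{\mu_i}$ be the open set of cycles with disjoint supports. The addition map $Y_\mu\to Y_n$ is \'etale. After this base change, $X_n$ becomes $\prod X_{\mu_i}$ and $\cF^k_n$ becomes $\boxtimes_i\cF^k_{\mu_i}$. We give a form of total degree $p$ in $\cF^k_n$ the parity $p+n(g-1+k)$. With the usual sign rule, these identifications are then compatible with permutations of the factors.

Let $S_n^r$ be the component of total size $n$ in the supersymmetric power $\Sym^r(\bigoplus_mQ_m)$, where the cohomological degree is added to the parity. This is a coherent sheaf on $Y_n$. It is the space of $\fS_r$-invariants in
\[
\bigoplus_\mu\bar Q_{\mu_1}\otimes\dots\otimes\bar Q_{\mu_r}\otimes\bC[(\bA^2)^r],
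\]
and its local cohomology can be computed on $(\bA^2)^r$. The preimage of $Y_n^{r-1}$ there has codimension two, and the preimage of $Y_n^1$ is a linear subspace of codimension $2r-2$. Hence
\begin{equation}\label{eq:depth}
H^p_{Y_n^{r-1}}(S_n^r)=0\quad(p\le1),\qquad H^p_{Y_n^1}(S_n^r)=0\quad(p\ne2r-2).
\end{equation}

If $\mu$ has length $r$, then the K\"unneth formula shows that the pullback of $V_n^r$ to $Y_\mu$ is $\boxtimes_iQ_{\mu_i}$. The map $\bigsqcup_\mu Y_\mu\to Y_n$ is an $\fS_r$-torsor over every infinitesimal neighborhood of $Y_n^r\setminus Y_n^{r-1}$. So descent gives an isomorphism
\begin{equation}\label{eq:generic}
V_n^r\cong S_n^r\quad\text{on }Y_n\setminus Y_n^{r-1}.
\end{equation}
By \eqref{eq:depth}, it extends uniquely to a morphism $\kappa_n^r\colon V_n^r\to S_n^r$ on $Y_n$. Note that $\kappa_n^1$ is the identity.

\begin{proposition}\label{prop:sym}
Assume that all $\kappa_m^r$ with $m<n$ are isomorphisms. Then $\kappa_n^r$ is injective for all $r$ and bijective for $r\ne2$. The cokernel $B_n$ of $\kappa_n^2$ is supported on $Y_n^1$ and embeds into $H^{n-1}_{\pi^{-1}(Y_n^1)}(X_n,\cF_n^k)$.
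\end{proposition}

\begin{proof}
The sets $Y_{(a,b)}$ with $a+b=n$ cover $Y_n\setminus Y_n^1$. On $Y_{(a,b)}$, the sheaves $V_n^r$ and $S_n^r$ become $\bigoplus_{i+j=r}V_a^i\boxtimes V_b^j$ and $\bigoplus_{i+j=r}S_a^i\boxtimes S_b^j$. The maps $\kappa_n^r$ and $\bigoplus\kappa_a^i\boxtimes\kappa_b^j$ agree away from $Y_n^{r-1}$, so they agree everywhere by \eqref{eq:depth}. Thus $\kappa_n^r$ is an isomorphism away from $Y_n^1$.

Consider the spectral sequence
\[
E_2^{p,n-r}=H^p_{Y_n^1}(V_n^r)\ \Longrightarrow\ H^{p+n-r}_{\pi^{-1}(Y_n^1)}(X_n,\cF_n^k).
\]
For $r=1$, only $p=0$ occurs. For $r\ge2$, it follows from \eqref{eq:depth} that
\[
E_2^{0,n-r}=\Ker\kappa_n^r,\qquad E_2^{1,n-r}=\Coker\kappa_n^r,
\]
and that the only other term in this row has $p=2r-2$. That term has total degree $n+r-2\ge n$. Therefore all terms of total degree at most $n-2$ survive. They must vanish, since $\pi^{-1}(Y_n^1)$ has codimension $n-1$. This proves the first claim. The differentials leaving $E^{1,n-2}$ land in total degree $n$ with $p\ge3$, where there are no terms. This proves the second.
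\end{proof}

\subsection{Comparison of dimensions}
Let $a$ and $l$ denote the arm and the leg of a box of a partition, and let $u=(u_1,\dots,u_g)$. Using the plethystic logarithm, define
\begin{gather*}
\cZ^k(q,z,u)=\sum_\lambda w^{|\lambda|}\prod_{\square\in\lambda}(-q^az^l)^k\,
\frac{\prod_{i=1}^g(q^a-u_i^{-1}z^{l+1})(q^{a+1}-u_iz^l)}{(q^a-z^{l+1})(q^{a+1}-z^l)},\\
\sum_{n\ge1}\bH_n^k(q,z,u)w^n=(q-1)(1-z)\Log\cZ^k(q,z,u).
\end{gather*}
The following is proved by Mellit \cite{Mel1} for $k=0$, and by Mozgovoy and O'Gorman \cite{MO} for $k>0$. The function $\bH_n^k$ is a Laurent polynomial. For a curve over $\mathbb F_q$ with Frobenius eigenvalues $u_i$ and $q/u_i$, the number of points of $M^k$ is $\bH_n^k(q,1,u)$, up to a sign and a power of $q$ that depend only on $g,n,k$. The cohomology of $M^k$ is pure, since scaling the Higgs field contracts this smooth variety onto a projective subvariety. So we obtain
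\begin{equation}\label{eq:betti}
\dim H^\bullet(M^k)=\big|\bH_n^k(1,1,-1,\dots,-1)\big|.
\end{equation}

Let $q$ and $z$ be the torus characters of the functions $x$ and $y$, and let $u_a$ record the degree of a form in the $a$-th factor. We write $\sch$ for the supercharacter with respect to the parity of $\cF_n^k$.

\begin{corollary}\label{cor:count}
Under the assumption of Proposition \ref{prop:sym}, write $B_n=\bar B_n[x,y]$. Then
\begin{equation}\label{eq:char}
\sch(\bar Q_n\oplus\bar B_n)=(-1)^n(u_1\cdots u_g)^n(qz)^{n(g-1)+1}\,\bH_n^k(q^{-1},z^{-1},u).
\end{equation}
In particular, $\dim\bar Q_n+\dim\bar B_n=\dim H^\bullet(M^k)$.
\end{corollary}

\begin{proof}
By the localization formula \cite[\S3]{Hai2}, the sum $\chi_m=\sum_r(-1)^{m-r}\sch V_m^r$ equals
\[
\sum_{|\lambda|=m}\prod_{\square\in\lambda}(-q^az^l)^{1-g-k}\,
\frac{\prod_{i=1}^g(1-u_iq^{a+1}z^{-l})(1-u_iq^{-a}z^{l+1})}{(1-q^{a+1}z^{-l})(1-q^{-a}z^{l+1})}.
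\]
This is the coefficient of $w^m$ in $\cZ^k(q^{-1},z^{-1},u)$, multiplied by $(u_1\cdots u_g)^m(qz)^{m(g-1)}$. On the other hand, Proposition \ref{prop:sym} shows that the coefficient of $w^n$ in $\Log\sum_m\chi_mw^m$ is
\[
(-1)^{n-1}\sch Q_n-(-1)^{n-2}\sch B_n=(-1)^{n-1}\frac{\sch(\bar Q_n\oplus\bar B_n)}{(1-q)(1-z)}.
\]
This gives \eqref{eq:char}. When $q=z=1$ and all $u_a=-1$, every homogeneous vector contributes to the left side of \eqref{eq:char} with the same sign. The last claim follows from \eqref{eq:betti}.
\end{proof}

\subsection{Large twists}

\begin{lemma}\label{lm:vanish}
If $k>gn$, then $H^{m-1}_{\pi^{-1}(Y_m^1)}(X_m,\cF_m^k)=0$ for $2\le m\le n$. Consequently, all $\kappa_m^r$ with $m\le n$ are isomorphisms, and $\dim\Tb/J^k=\dim H^\bullet(M^k)$.
\end{lemma}

\begin{proof}
On a projective space, $\Omega^p(j)$ is globally generated for $j>p$. The same is then true on $X_m$, which is embedded by $\cO(1)$ into the product of a projective and an affine space. The symplectic form gives $\Omega^p\cong\Omega^{2m-p}$, so $\Omega^\bullet(m+1)$ is globally generated. Since $g-1+k\ge g(m+1)$, so is
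\[
(\cF_m^k)^\vee\cong(\Omega^\bullet)^{\otimes g}(g-1+k).
\]
The functor $H^{m-1}(\bar X_m,-)$ is right exact, and it kills $\cO$ by the Grauert--Riemenschneider theorem. Hence it kills $(\cF_m^k)^\vee$, and the vanishing follows from \eqref{eq:dual}. The other claims follow by induction from Proposition \ref{prop:sym} and Corollary \ref{cor:count}.
\end{proof}

\begin{lemma}\label{lm:inj}
If $k>gn$, then the restriction $H^{n-1}(X_n,\cF_n^k)\to H^{n-1}(X_n^\circ,\cF_n^k)$ is injective.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. The embedding $j\colon X_m^\circ\to X_m$ is affine. We mark by $\circ$ the modules obtained from the quasi-coherent sheaves $j_*j^*\cF_m^k$ in place of $\cF_m^k$. The proof of \eqref{eq:generic} applies to them as well.

On $Y'=Y_n\setminus Y_n^1$, the top direct image under $\pi$ has degree $n-2$. Restriction to $\pi^{-1}(Y')$, the edge map of the Leray spectral sequence, and \eqref{eq:generic} give a commutative diagram
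\[
\begin{array}{ccc}
Q_n&\longrightarrow&H^1(Y',S_n^2)\\
\big\downarrow&&\big\downarrow\\
Q_n^\circ&\longrightarrow&H^1(Y',S_n^{2,\circ}).
\end{array}
\]
The upper map is injective. Indeed, the restriction to $\pi^{-1}(Y')$ is injective by Lemma \ref{lm:vanish}. The other terms of total degree $n-1$ in the Leray spectral sequence are the groups $H^{r-1}(Y',V_n^r)=H^r_{Y_n^1}(S_n^r)$ with $r\ge3$, and they vanish by \eqref{eq:depth}.

The right vertical map is obtained by taking $\fS_2$-invariants in
\[
\bigoplus_{a+b=n}\bar Q_a\otimes\bar Q_b\otimes H^1(\Conf_2,\cO)\longrightarrow
\bigoplus_{a+b=n}\bar Q_a^\circ\otimes\bar Q_b^\circ\otimes H^1(\Conf_2,\cO).
\]
It is injective by induction. Hence so is the left vertical map.
\end{proof}

\begin{proposition}\label{prop:cutJ}
If $k>gn$, then $\Tb\cap\fc_\ell\subset J^k$.
\end{proposition}

\begin{proof}
Let $\phi=\sum_A\phi_A\prod_{i\in A,\,j\notin A}(y_i-y_j)^\ell$ belong to $\Tb$. Subtracting from the $y_i$ and the $s_i$ their averages, we may assume that $\phi_A\in\Ab$. Pullback along a finite \'etale cover is injective on cohomology. So, by Lemmas \ref{lm:T} and \ref{lm:inj}, it is enough to show that each class
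\[
\phi_A\Delta_A^{-\ell}\Delta_{A'}^{-\ell}v
\]
maps to zero in $H^{n-1}(\Confb_n,(\Omega^\bullet)^{\otimes g})$. Here $A'$ is the complement of $A$, and $\Delta_A,\Delta_{A'}$ are the Vandermonde products in the corresponding variables. This local cohomology class extends to the larger open set
\[
\Confb_A\times\Confb_{A'}\times\bA^2,
\]
where points of $A$ may collide with points of $A'$. The morphism $\Confb_m\to\bar X_m$ is affine, so the cohomology of a trivial bundle on this open set vanishes above degree $(|A|-1)+(|A'|-1)=n-2$.
\end{proof}

\section{Relations between tautological classes}\label{sec:higgs}

\subsection{Nodal spectral curves}
Let $\Gamma$ be the graph with vertices $1,\dots,n$ and with $\ell$ edges between any two of them. Let $W$ be the vector space with coordinates $a_e,b_e$ for each edge $e$. If $e$ joins $i<j$, the torus $\bT=U(1)^n$ acts on these coordinates with weights $\pm(y_i-y_j)$. Let $W'\subset W$ be the open set where the edges with $a_eb_e\ne0$ connect all the vertices.

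The complex moment map of $W$ has components $\sum_{e\ni i}\pm a_eb_e$. Consider its fiber over a vector whose coordinates have sum zero but no vanishing proper subsum. This fiber lies in $W'$, and its quotient by the complexified torus is a smooth hypertoric variety. By \cite{Ko,HS}, the $\bT$-equivariant cohomology of the fiber is the quotient of $\bC[y_1,\dots,y_n]$ by the products of the weights over the cuts of $\Gamma$. These products are the generators of $\fc_\ell$. Therefore
\begin{equation}\label{eq:hypertoric}
\Ker\big(\bC[y_1,\dots,y_n]\to H^\bullet_\bT(W')\big)\subset\fc_\ell.
\end{equation}

\begin{proposition}\label{prop:Icut}
If $k\ge2$, then $I^k\subset\fc_\ell$.
\end{proposition}

\begin{proof}
Since $\ell\ge2g$, the bundle $L$ has no base points. Choose $\sigma_1,\dots,\sigma_n\in H^0(L)$ such that $\prod_{i<j}(\sigma_i-\sigma_j)$ has simple zeros. We label the zeros $p_e$ of $\sigma_i-\sigma_j$ by the edges $e$ joining $i$ and $j$. Fix integers $s_1,\dots,s_n$ with sum $d$. Over $\cJ=\prod\Pic^{s_i}(C)$ we have the family of Higgs bundles
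\[
\cE_0=\bigoplus_i(\cL_i,\sigma_i),
\]
where the $\cL_i$ are Poincar\'e bundles trivialized at a point of $C$. The torus $\bT$ acts by scaling the summands. The equivariant Chern class of $\cL_i$ is $c_i$, where the $\theta_i^a$ now form a basis of $H^1(\cJ)$. We shall deform $\cE_0$ to a family of stable Higgs bundles.

\emph{Deformations.} The deformation complex of $\bigoplus(L_i,\sigma_i)$ is the sum of the complexes
\[
L_iL_j^{-1}\xrightarrow{\ \sigma_i-\sigma_j\ }L_iL_j^{-1}L.
\]
Its second hypercohomology is $H^1(L)^{\oplus n}=0$, so the stack of Higgs bundles is smooth at this point. The part of the first hypercohomology with $i\ne j$ is
\[
\bigoplus_e\ (L_iL_j^{-1}L)_{p_e}\oplus(L_jL_i^{-1}L)_{p_e}.
\]
These spaces form a vector bundle $\cN$ on $\cJ$. Its line summands are topologically trivial, so $\cN\cong\cJ\times W$ as a smooth $\bT$-bundle.

\emph{Smoothing the nodes.} Trivialize $L$ near $p_e$, and consider a Higgs bundle whose characteristic polynomial is close to that of $\cE_0$. On a small disc around $p_e$, it has two eigenvalues close to $\sigma_i$ and $\sigma_j$. The square of their difference is a holomorphic function with a single critical point. Let $\delta_e$ be the critical value; it is a holomorphic function of the characteristic polynomial. If $\delta_e\ne0$, then the $i$-th and $j$-th sheets of the spectral curve are joined by two simple branch points. Hence, if the edges with $\delta_e\ne0$ connect all the vertices, then the spectral curve is integral and the Higgs bundle is stable.

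Take a holomorphic deformation of $\bigoplus(L_i,\sigma_i)$ with parameter $\varepsilon$, whose class has components $(a_e,b_e)$ in $\cN$. Near $p_e$ we can split off a block of rank two, by a change of trivialization of the form $1+O(\varepsilon)$. The off-diagonal entries of this block are $O(\varepsilon)$, and their first-order terms at $p_e$ are $a_e$ and $b_e$. The discriminant of the block is $(\varphi_{ii}-\varphi_{jj})^2+4\varphi_{ij}\varphi_{ji}$, and $\varphi_{ii}-\varphi_{jj}$ is a local coordinate on $C$. Therefore
\begin{equation}\label{eq:hessian}
\delta_e=4\varepsilon^2a_eb_e+O(\varepsilon^3).
\end{equation}

\emph{A family of stable Higgs bundles.} Write a smooth open substack containing all members of $\cE_0$ as $[R/GL_m]$. Here the variety $R$ parametrizes Higgs bundles with a basis of the sections of a fixed, sufficiently positive twist of $E$. For $\cE_0$ these sections form a vector bundle on $\cJ$. Let $\Fr\to\cJ$ be its unitary frame bundle for a $\bT$-invariant metric. The classifying map $\Fr\to R$ is $U(m)$-equivariant and $\bT$-invariant, and the pullback of the tangent bundle of $R$ surjects onto the pullback of $\cN$. Split this surjection equivariantly, and choose a $U(m)$-invariant Riemannian metric on $R$.

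Let $W_0\subset W'$ be compact and $\bT$-stable. For small $\varepsilon\ge0$, the formula $\nu\mapsto\exp(\varepsilon\nu)$ defines equivariant maps $\Fr\times W_0\to R$. They are homotopic, so they induce the same homomorphism
\[
H^\bullet_{U(m)}(R)\to H^\bullet(\cJ)\otimes H^\bullet_\bT(W_0).
\]
By \eqref{eq:hessian}, the function $\delta_e$ on $R$ vanishes to second order along the image of $\Fr$, with quadratic term $4a_eb_e$. By compactness, our map lands in the stable locus for small $\varepsilon>0$. Thus the homomorphism kills every $\phi\in I^k$. For $\varepsilon=0$, it evaluates $\phi$ on $\cE_0$.

As $W_0$ is arbitrary, $\phi$ vanishes in $H^\bullet(\cJ)\otimes H^\bullet_\bT(W')$. By \eqref{eq:hypertoric}, the image of $\phi$ in $\A/\fc_\ell$, viewed as a polynomial in the $s_i$, vanishes at all integer points with $\sum s_i=d$. This polynomial is killed by $\sum\dd/\dd s_i$, so it is zero.
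\end{proof}

\subsection{Hecke modifications}

\begin{proposition}\label{prop:hecke}
If $k\ge1$, then $D_{f_1}\cdots D_{f_k}I^k\subset I^0$ for all alternating translation-invariant polynomials $f_1,\dots,f_k$.
\end{proposition}

\begin{proof}
Let $\tilde M$ parametrize points of $M^k$ together with a complete flag in each $E_{p_j}$ preserved by the residue of $\varphi$. The eigenvalues of the residues define a morphism
\[
h\colon\tilde M\to\Big\{\xi\in(\bC^n)^k:\sum_{j,i}\xi_{ji}=0\Big\}.
\]
We claim that $h$ is smooth. Add to a point of $M^k$ a basis of each $E_{p_j}$, and consider the residue map to $\mathfrak{gl}_n^k$. The cokernel of its differential embeds into the second hypercohomology of the complex $\End E\otimes KL^{-1}\to\End E\otimes K$. By Serre duality, this group is dual to $\End(E,\varphi)=\bC$. So the residue map is a submersion to the hyperplane of total trace zero. Restricting to upper triangular residues and passing to the quotient proves the claim.

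Fix a universal bundle, and let $\eta_{ji}\in H^2(\tilde M)$ be the Chern classes of the graded pieces of the flags. Then $\sum_i\eta_{ji}^m=\beta_m$ for every $j$. Let $\phi\in I^k$, written as a polynomial in the free generators of $\T$. For $\nu\in(\bC^n)^k$, let $\phi_\nu\in H^\bullet(\tilde M)$ be obtained by the substitution
\begin{equation}\label{eq:shift}
\alpha_m\mapsto\alpha_m+m\sum_{j,i}\nu_{ji}\eta_{ji}^{m-1}.
\end{equation}

Call $\xi$ generic if $\xi_{j1},\dots,\xi_{jn}$ are distinct for each $j$, and $\sum_j\sum_{i\in A_j}\xi_{ji}\ne0$ for all nonempty proper subsets $A_j$ of equal size. By the residue theorem, a Higgs bundle with generic eigenvalues has no nonzero proper invariant subbundle, so it is stable. Near $p_j$ it splits into eigenline bundles. For integral $\nu$, twisting the $i$-th of them by $\nu_{ji}p_j$ gives another Higgs bundle with the same eigenvalues. Over $h^{-1}(\xi)$, this operation adds $\omega\sum\nu_{ji}e^{\eta_{ji}}$ to the Chern character of the universal bundle. This is the substitution \eqref{eq:shift}.

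It follows that $\phi_\nu$ vanishes on $h^{-1}(\xi)$ for generic $\xi$ and integral $\nu$ with $\sum\nu_{ji}=0$. Now $\phi_\nu$ is polynomial in $\nu$. It does not change if one number is added to all the $\nu_{1i}$, by \eqref{eq:chain} and the definition of $\Tb$. So the vanishing holds for all $\nu$. Since $h$ is a submersion, any compact cycle in $h^{-1}(0)$ can be moved into a nearby generic fiber. Hence $\phi_\nu$ vanishes on $h^{-1}(0)$. In particular, it vanishes on the locus of zero residues, which is the fiber product of $k$ flag bundles over $M^0$.

Put $x_{ji}=\sum_mm\eta_{ji}^{m-1}\dd/\dd\alpha_m$, so that $\phi_\nu=\exp(\sum\nu_{ji}x_{ji})\phi$. Differentiating in $\nu$ and multiplying by polynomials in the $\eta_{ji}$, we find that
\[
\prod_{j=1}^kf_j(x_{j1},\dots,x_{jn};\eta_{j1},\dots,\eta_{jn})\,\phi=0
\]
on this locus. The pushforward along a flag bundle sends an alternating polynomial in the Chern roots to $\pm n!$ times its quotient by the Vandermonde product. By \eqref{eq:chain}, pushing forward to $M^0$ gives $D_{f_1}\cdots D_{f_k}\phi\in I^0$.
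\end{proof}

\subsection{Main result}

\begin{theorem}\label{th:main}
For $k>gn$ we have $I^k=\Tb\cap\fc_\ell=J^k$. For $k=0$ we have $I^0=J^0$, and all the maps $\kappa_n^r$ are isomorphisms.
\end{theorem}

\begin{proof}
Let $k>gn$. Propositions \ref{prop:Icut} and \ref{prop:cutJ} give $I^k\subset\Tb\cap\fc_\ell\subset J^k$. By Lemma \ref{lm:vanish},
\[
\dim\Tb/I^k\le\dim H^\bullet(M^k)=\dim\Tb/J^k,
\]
so both inclusions are equalities. Lemma \ref{lm:descent} and Proposition \ref{prop:hecke} now give
\begin{equation}\label{eq:J0}
J^0=\sum D_{f_1}\cdots D_{f_k}J^k=\sum D_{f_1}\cdots D_{f_k}I^k\subset I^0.
\end{equation}

For $k=0$ we argue by induction on $n$. By \eqref{eq:J0}, Markman's theorem and Corollary \ref{cor:count},
\[
\dim\bar Q_n=\dim\Tb/J^0\ge\dim\Tb/I^0=\dim H^\bullet(M^0)=\dim\bar Q_n+\dim\bar B_n.
\]
Hence $I^0=J^0$ and $B_n=0$. By Proposition \ref{prop:sym}, all $\kappa_n^r$ are isomorphisms.
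\end{proof}

\begin{proof}[Proof of Theorems \ref{th:A} and \ref{th:B}]
We have isomorphisms of $\Tb$-modules
\[
H^\bullet(M_{n,d})=\Tb/I^0=\Tb/J^0=H^{n-1}(\bar X_n,\cF_n),
\]
and $\Tb$ acts on the right side by \eqref{eq:cartan}. This gives the first isomorphism of Theorem \ref{th:A}. The second is given by the maps $\kappa_n^r$. The generator of $\bar Q_m$ has total parity $gm+m(g-1)+(m-1)$, which is odd, so the symmetric power becomes an exterior power. Theorem \ref{th:B} follows from Theorem \ref{th:main} and \eqref{eq:J0}.
\end{proof}

\begin{example}
Let $n=g=2$ and $k=5$, so that $\ell=7$. Write $y,s,\theta^a$ for the differences of the variables with indices $1$ and $2$, and put $\Theta=\theta^1\theta^3+\theta^2\theta^4$. Then $\Theta^3=0$. The classes attached to $F=y^2$ are
\[
\beta=y^2,\qquad\psi^a=2y\theta^a,\qquad\alpha=2(sy-\Theta).
\]
Put $\gamma=\psi^1\psi^3+\psi^2\psi^4=4y^2\Theta$. The element $2\alpha^6\beta+3\alpha^5\gamma$ is divisible by $y^7$. For $f=x_1-x_2$, the operator $D_f$ is a nonzero multiple of $\dd/\dd\alpha$. Applying it five times, we obtain the relation $4\alpha\beta+\gamma=0$ in $H^6(M_{2,1})$.
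\end{example}

\section{Applications}\label{sec:appl}

In this section $k=0$ and $M=M_{n,d}$. We put $N=n^2(g-1)+1=\frac12\dim M$.

\subsection{Automorphisms of the plane}
By a module coinduced from a finite-dimensional $L_0(\HH_2)$-module we mean the space of polynomial sections of an $\HH_2$-equivariant vector bundle on the plane with that fiber at the origin.

\begin{corollary}
The group of polynomial automorphisms of the plane and the Lie algebra of all polynomial vector fields act on $H^\bullet(M)[x,y]$. The field $-my^{m-1}\dd_x$ with Hamiltonian $y^m$ acts by $\alpha_m\in\Tb[\alpha_1,\beta_1]$, where $\alpha_1=-\dd_x$ and $\beta_1=ny$. This module has a finite filtration whose quotients are coinduced from finite-dimensional $L_0(\HH_2)$-modules.
\end{corollary}

\begin{proof}
Automorphisms and vector fields of the plane act on the pair $(X_n,\cF_n)$. So the first two claims follow from Theorem \ref{th:A} and \eqref{eq:cartan}. The coherent sheaf $H^{n-1}(X_n,\cF_n)$ on $Y_n$ is supported on $Y_n^1\cong\bA^2$. The powers of the ideal of $Y_n^1$ give a finite invariant filtration. Its quotients are equivariant coherent sheaves on $\bA^2$, and they are locally free because translations act transitively.
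\end{proof}

\begin{remark}
In \cite{HMMS}, too, the Hamiltonians $y^m$ act by tautological classes. We have not compared the normalizations of the two actions, and nothing above depends on such a comparison.
\end{remark}

\subsection{Mixed Hodge polynomials}
Identify $H^\bullet(M)$ with the cohomology of the twisted character variety, and let $W_\bullet$ be the weight filtration of the latter. The next formula is equivalent to \cite[Conjecture 4.2.1]{HRV}; compare \cite[\S1.2]{Mel2}.

\begin{corollary}
We have
\[
\sum_{i,j}(-1)^i\dim\Gr^W_{2j}H^i(M)\,q^{j-i/2}z^{N-i/2}=\bH_n^0\big(q,z,\sqrt{qz},\dots,\sqrt{qz}\big).
\]
\end{corollary}

\begin{proof}
By \cite{Sh}, the generators of $\Tb$ attached to a homogeneous $F$ of degree $m$ have Hodge type $(m,m)$. Put $u_a=(qz)^{-1/2}$. Then $\beta_F$, $\psi_F^a$ and $\alpha_F$ have characters $z^m$, $z^{m-1/2}q^{-1/2}$ and $z^{m-1}q^{-1}$. So a monomial of cohomological degree $i$ and type $(j,j)$ has character $z^{i/2}q^{i/2-j}$. By Lemma \ref{lm:T}, the generator of $\bar Q_n$ has supercharacter
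\begin{equation}\label{eq:gen}
(-1)^n(u_1\cdots u_g)^nq^{n(g-1)+1}z^{-n(n-1)(g-1)}.
\end{equation}
Divide \eqref{eq:char} by this monomial, using $B_n=0$, and invert $q$ and $z$.
\end{proof}

\subsection{Maximal integrable quotients}
The subalgebra $\fsl_2\subset L_0(\HH_2)$ of linear vector fields acts on $\bar X_n$. By Lemma \ref{lm:T}, it acts on $\Tb$. By \eqref{eq:gen} the unit has weight $N$, and the classes attached to $F$ lower the weight by $\deg F$. So $\Tb$ is a bounded $\fsl_2$-module with finite-dimensional weight spaces. Let $\mathbf I(\Tb)$ be its maximal integrable quotient. This is the functor that produces Weyl modules from induced modules in \cite{DM}. Theorem \ref{th:A} gives a surjection $\mathbf I(\Tb)\to H^\bullet(M)$.

\begin{proposition}
If $n\le3$, then $H^\bullet(M)\cong\mathbf I(\Tb)$.
\end{proposition}

\begin{proof}
Let $\cG$ be the local cohomology sheaf $\mathcal H^{n-1}_P(\cF_n^\vee)$ on $\bar X_n$. The residue pairing identifies the restricted dual of $\Tb$ with $\Gamma(\bar U,\cG)$. By \eqref{eq:dual}, it identifies $H^\bullet(M)^*$ with the subspace $\Gamma(\bar X_n,\cG)$. We must show that every finite-dimensional $\fsl_2$-submodule $V\subset\Gamma(\bar U,\cG)$ consists of global sections.

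The set $P'=P\cap(SL_2\cdot\bar U)$ of curvilinear subschemes is smooth and irreducible. Along it, $\cG$ is a union of iterated extensions of vector bundles on $P'$. The action on $V$ integrates to a representation $\rho$ of $SL_2$. For $c\in V$, the sections $\rho(\tau)c$ and $\tau_*c$, as functions of $\tau\in SL_2$, have the same Taylor expansion at the identity. So they coincide wherever both are defined. Thus $c=\tau_*(\rho(\tau)^{-1}c)$ extends to every translate $\tau\bar U$, and hence over $P'$.

For $n\le2$ we have $P'=P$. For $n=3$, the complement of $P'$ in $P$ is one point of the smooth fourfold $\bar X_3$. The obstruction to extending $c$ lies in the third local cohomology of $\cF_3^\vee$ at this point, which is zero.
\end{proof}

For $n\ge4$, the complement of $P'$ in $P$ has codimension one, and this argument does not show that integrability accounts for all the relations of Theorem \ref{th:B}.

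\begin{thebibliography}{99}

\bibitem{CDP}
Wu-Yen Chuang, Duiliu-Emanuel Diaconescu, and Guang Pan, \emph{BPS states and the $P=W$ conjecture}, Moduli spaces, London Math. Soc. Lecture Note Ser., vol. 411, Cambridge University Press, 2014, pp.~132--150.

\bibitem{DM}
Vladimir Dotsenko and Sergey Mozgovoy, \emph{Global Weyl modules for thin Lie algebras are finite-dimensional}, 2024, arXiv:2411.17550.

\bibitem{EK}
Richard Earl and Frances Kirwan, \emph{Complete sets of relations in the cohomology rings of moduli spaces of holomorphic bundles and parabolic bundles over a Riemann surface}, Proc. London Math. Soc. \textbf{89} (2004), 570--622.

\bibitem{Ef}
Alexander Efimov, \emph{Cohomological Hall algebra of a symmetric quiver}, Compos. Math. \textbf{148} (2012), 1133--1146.

\bibitem{GKO}
Eugene Gorsky, Oscar Kivinen, and Alexei Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, 2022, arXiv:2204.00303.

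\bibitem{Hai1}
Mark Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. \textbf{193} (1998), 201--224.

\bibitem{Hai2}
Mark Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. \textbf{149} (2002), 371--407.

\bibitem{Har}
Robin Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math., vol. 156, Springer, 1970.

\bibitem{HMMS}
Tam\'as Hausel, Anton Mellit, Alexandre Minets, and Olivier Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, 2022, arXiv:2209.05429.

\bibitem{HRV}
Tam\'as Hausel and Fernando Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem{HS}
Tam\'as Hausel and Bernd Sturmfels, \emph{Toric hyperk\"ahler varieties}, Doc. Math. \textbf{7} (2002), 495--534.

\bibitem{HT}
Tam\'as Hausel and Michael Thaddeus, \emph{Relations in the cohomology ring of the moduli space of rank $2$ Higgs bundles}, J. Amer. Math. Soc. \textbf{16} (2003), 303--329.

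\bibitem{Ko}
Hiroshi Konno, \emph{Cohomology rings of toric hyperk\"ahler manifolds}, Internat. J. Math. \textbf{11} (2000), 1001--1026.

\bibitem{Mar}
Eyal Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. \textbf{544} (2002), 61--82.

\bibitem{MS}
Davesh Maulik and Junliang Shen, \emph{The $P=W$ conjecture for $\mathrm{GL}_n$}, Ann. of Math. \textbf{200} (2024), 529--556.

\bibitem{MM}
Mirko Mauri and Luca Migliorini, \emph{Hodge-to-singular correspondence for reduced curves}, J. Eur. Math. Soc.

\bibitem{Mel1}
Anton Mellit, \emph{Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. \textbf{221} (2020), 301--327.

\bibitem{Mel2}
Anton Mellit, \emph{Cell decompositions of character varieties}, 2019, arXiv:1905.10685.

\bibitem{MO}
Sergey Mozgovoy and Ronan O'Gorman, \emph{Counting twisted Higgs bundles}, Math. Res. Lett. \textbf{29} (2022), arXiv:1901.02439.

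\bibitem{Nak}
Hiraku Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, University Lecture Series, vol.~18, American Mathematical Society, 1999.

\bibitem{Nit}
Nitin Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. \textbf{62} (1991), 275--300.

\bibitem{RW}
Lev Rozansky and Edward Witten, \emph{Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math. (N.S.) \textbf{3} (1997), 401--458.

\bibitem{Sch}
Olivier Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016), 297--362.

\bibitem{SV}
Olivier Schiffmann and Eric Vasserot, \emph{On the pure part of the cohomology of character varieties}, 2026, arXiv:2611.18560.

\bibitem{Sh}
Vivek Shende, \emph{The weights of the tautological classes of character varieties}, Int. Math. Res. Not. (2017), no.~22, 6832--6840.

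\end{thebibliography}

\end{document}
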